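\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\fz}{\mathfrak z}
\newcommand{\negl}{o_\infty}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Metastability in a Chain of Bistable Diffusions:\\
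The Eyring--Kramers Law in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study a ring of $N$ overdamped particles in a quartic double well, with
nearest-neighbour coupling and weak noise. For every fixed coupling
strength, we obtain the sharp small-noise asymptotics of the spectral gap of
the infinite chain, and of all exponentially long rings. The gap is
equivalent to $4D\rho^2$, where $\rho$ is the density of kinks and $D$ is the
rate at which a kink crosses the Peierls--Nabarro barrier. This is an
Eyring--Kramers law whose prefactor involves two Fredholm determinants, and
whose activation energy is the sum of the energies of a bond-centred and a
site-centred kink. The same activation energy governs the gap whenever
$N\to\infty$, at any speed. The proof compares the system with a hidden Ising
chain, through a weighted Poincar\'e inequality with sharp constant. It also
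uses the nondegeneracy of both kinks, which we establish for all couplings by
counting complex heteroclinic orbits.
\end{abstract}

\leftline{\small 2020 {\it Mathematics Subject Classification.\/}
60K35, 60J60 (primary), 37L60, 82C31 (secondary)}

\section{Introduction}

In a long chain of noisy bistable units, weak noise and large size pull in
opposite directions. For a fixed number of units, the system stays near the
minima of its potential. Its relaxation time is then determined by a few
saddles, through the Arrhenius law~\cite{FW,HKS} and the Eyring--Kramers
formula~\cite{BEGK,BGK}. If the size tends to infinity first, typical
configurations contain a positive density of interfaces. They lie infinitely
far above the minima, and the finite-dimensional theory does not apply.

Berglund, Fernandez and Gentz~\cite{BFG1} proposed a ring of $N$ particles in
a quartic double well as a model for such systems. They asked how transition
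times and critical configurations depend on the coupling strength $\gamma$.
For general $N$, they answered this question for small $\gamma$, where they
noted an analogy with the kinetic Ising model, and for $\gamma$ near or above
the synchronisation threshold, which is of order $N^2$. In~\cite{BFG2} they
treated all couplings of order $N^2$ for large $N$.

Eyring--Kramers formulas with errors uniform in $N$ have since been proved
for transition times~\cite{BBM,Barret,BG} and for the spectral
gap~\cite{DL,BD1}; see also~\cite{BD2}. These results keep $\gamma$ of order
$N^2$. The ring then approximates a stochastic partial differential equation
on a bounded interval, and has two metastable states. Much less is known at
fixed $\gamma$, where interfaces are pinned by the lattice and the number of
metastable states is exponential in $N$. The gap stays positive as
$N\to\infty$~\cite{Zeg}, but the explicit lower bound in~\cite{BaDa} is doubly
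exponentially small in the inverse temperature. To our knowledge, even the
exponential order of the gap has not been determined.

The physical picture is that interfaces, or kinks, are created in pairs,
diffuse and annihilate~\cite{BC,HL}. The relaxation time should be the time a
kink needs to diffuse over one correlation length~\cite{CST}, as it is in
Glauber's solvable model~\cite{Glauber}. For the continuum field, the static
part of this picture was proved in~\cite{BBD}.

Our aim is to prove this prediction for the relaxation time of the chain,
with the exact constant and for every $\gamma>0$. The main difficulty is the
lower bound on the gap. It has to hold for functions of arbitrarily many
kinks, and no constant factor may be lost. We couple the Gibbs measure to a
hidden Ising chain, whose block dynamics can be analysed exactly. On each
block we then prove a Poincar\'e inequality with parabolic weights. Both steps
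are saturated by the magnetisation, and so their combination is sharp. The
other ingredients are adapted from known methods: path
arguments~\cite{HKS}, Gaussian estimates at a saddle~\cite{BEGK}, path
coupling~\cite{BuDy}, two-scale decompositions~\cite{GOVW}, Lyapunov
functions~\cite{BBCG}, and the min--max inequality of Aubry--Mather theory.

The model and the results are presented in Section~\ref{sec_res}.
Section~\ref{sec_kink} classifies the kinks, and Section~\ref{sec_loc}
collects estimates on short pieces of the chain. The upper bound on the gap is
proved in Section~\ref{sec_up}. Section~\ref{sec_meso} contains the weighted
Poincar\'e inequality, and Section~\ref{sec_low} deduces the lower bound.
Appendix~\ref{app} treats rings of subexponential length.

\section{Model and Results}
\label{sec_res}

\subsection{Definition of the Model}

Fix $\gamma>0$. On $\Lambda=\Z/N\Z$ we consider the system
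\begin{equation}
\label{sde}
\dd x_i=\Bigl[x_i-x_i^3+\frac\gamma2\Delta x_i\Bigr]\dd t+\sigma\dd\beta_i(t)\;,
\qquad \Delta x_i=x_{i+1}-2x_i+x_{i-1}\;,
\end{equation}
where the $\beta_i$ are independent Brownian motions. We write
$\eps=\sigma^2/2$. The process is reversible for the probability measure
$\mu_N$ with density proportional to $\e^{-V/\eps}$, where
\[
V(x)=\sum_iU(x_i)+\frac\gamma4\sum_i(x_{i+1}-x_i)^2\;,
\qquad U(y)=\frac14(y^2-1)^2\;.
\]
Its spectral gap is
\begin{equation}
\label{gap}
\lambda_N=\inf_f\frac{\cE(f)}{\Var f}\;,\qquad
\cE(f)=\sum_i\cE_i(f)\;,\qquad \cE_i(f)=\eps\,\E\bigl[(\partial_if)^2\bigr]\;,
\end{equation}
where $f$ is smooth, nonconstant, and bounded together with its gradient. As
$N\to\infty$, the measures $\mu_N$ converge locally to a stationary Markov
chain $\mu_\infty$ indexed by $\Z$ (see Section~\ref{sec_up}). The gap
$\lambda_\infty$ of the infinite system is defined by~\eqref{gap} for
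$\mu_\infty$, with $f$ depending on finitely many coordinates.

\subsection{Kinks}

A \emph{kink} is a nondecreasing solution $x\in\R^\Z$ of
\begin{equation}
\label{stat}
\frac\gamma2\Delta x_n=x_n^3-x_n\;,\qquad \lim_{n\to\pm\infty}x_n=\pm1\;.
\end{equation}
Its Hessian is the operator $\cH_x=-\frac\gamma2\Delta+3x^2-1$ on
$\ell^2(\Z)$. We also set $\cH_0=-\frac\gamma2\Delta+2$.

\begin{theorem}[Classification of kinks]
\label{thm_kink}
For every $\gamma>0$ there are exactly two kinks up to translation: a
bond-centred kink $B$, with $B_{1-n}=-B_n$, and a site-centred kink $S$, with
$S_{-n}=-S_n$. Both converge exponentially fast to their limits. The operator
$\cH_B$ is positive definite, and $\cH_S$ is invertible with exactly one
negative eigenvalue $-\nu$.
\end{theorem}

These solutions are also the dark solitons of the discrete nonlinear
Schr\"odinger equation. They are analysed for small coupling in~\cite{PK}, and
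by exponential asymptotics for large coupling in~\cite{LKP}. We set
\[
E_B=V(B)\;,\quad E_S=V(S)\;,\quad
d_B=\det(\cH_B\cH_0^{-1})\;,\quad d_S=\det(\cH_S\cH_0^{-1})\;.
\]
The Fredholm determinants exist because $1-B^2$ and $1-S^2$ are summable. The
\emph{kink density} and the \emph{hopping rate} are
\begin{equation}
\label{rhoD}
\rho=\frac{\e^{-E_B/\eps}}{\sqrt{d_B}}\;,\qquad
D=\frac\nu{2\pi}\sqrt{\frac{d_B}{|d_S|}}\,\e^{-(E_S-E_B)/\eps}\;.
\end{equation}
The difference $E_S-E_B>0$ is the Peierls--Nabarro barrier.

\subsection{Relaxation Rate}

Our main result involves the activation energy $H=E_B+E_S$ and the rate
\begin{equation}
\label{lstar}
\lambda_\star=4D\rho^2=\frac{2\nu}{\pi\sqrt{d_B|d_S|}}\,\e^{-2H/\sigma^2}\;.
\end{equation}

\begin{theorem}[Eyring--Kramers law in the thermodynamic limit]
\label{thm_main}
For every $\gamma>0$ and every $\delta>0$,
\[
\lim_{\eps\to0}\ \sup_{\e^{\delta/\eps}\le N\le\infty}\
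\Bigl|\frac{\lambda_N}{\lambda_\star}-1\Bigr|=0\;.
\]
\end{theorem}

The same formula thus holds for $N\ll1/\rho$, when the ring typically contains
no kink, and for $N\gg1/\rho$, when it contains many. On the exponential
scale, no relation between $N$ and $\eps$ is needed.

\begin{theorem}[Arrhenius law for all large rings]
\label{thm_arr}
For every $\gamma>0$, we have $\eps\log\lambda_N\to-H$ as $\eps\to0$ and
$N\to\infty$, in any manner. In particular, the two limits commute.
\end{theorem}

The rate $\lambda_\star$ can be observed on the magnetisation $M=\sum_ix_i$.

\begin{cor}[Relaxation and transition times]
\label{cor}
Consider the stationary solution of~\eqref{sde}. Let $\eps\to0$, with
$\e^{\delta/\eps}\le N<\infty$.
\begin{itemize}
\item The correlation coefficient of $M(0)$ and $M(t)$ equals
$\e^{-\lambda_\star t}+o(1)$, uniformly in $t\ge0$.
\item If in addition $\rho N\to0$, then $M(t/\lambda_\star)/N$ converges, in
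finite-dimensional distributions, to the stationary Markov chain on $\{-1,1\}$
with jump rate $1/2$.
\end{itemize}
\end{cor}

In the second case, the ring therefore switches between its two synchronised
states on the time scale $2/\lambda_\star$, whatever its length. We add three
comments.
\begin{itemize}
\item The energy $H$ is that of a large droplet with one edge at rest and the
other on top of the Peierls--Nabarro barrier. For small $\gamma$ one has
$E_B=\gamma+O(\gamma^2)$ and $E_S=\frac14+\frac\gamma2+O(\gamma^2)$. This
recovers the barrier $\frac14+\frac32\gamma+O(\gamma^2)$ of~\cite{BFG1}.
\item For $N\ll1/\rho$, the absence of $N$ from~\eqref{lstar} has a simple
explanation. A growing droplet crosses about $N$ layers of saddles in series,
and each layer consists of $2N$ saddles in parallel.
\item The coupling is arbitrary but fixed, and we claim no uniformity as
$\gamma\to0$ or $\gamma\to\infty$. For rings of subexponential length we
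determine the exponent, but not the prefactor.
\end{itemize}

\subsection{Notation}

Constants $C,c>0$ and error terms are uniform in $N$, in boundary values and
in test functions. We write $X\lesssim Y$ for $X\le\e^{o(1/\eps)}Y$. The symbol
$\negl$ denotes a quantity which is $O(\e^{-k/\eps})$ for every $k$. Set
\[
r=8\lceil\log^2\eps\rceil\;,\qquad \eta=r^{-1/4}\;,\qquad a=\lceil\eps^{-2}\rceil\;.
\]
A site $i$ is \emph{good} if $\bigl||x_i|-1\bigr|\le\eta$. A bond $(i,i+1)$ is a
\emph{crossing} if $x_ix_{i+1}\le0$. A \emph{window} is an interval of length
between $r$ and $r^3$.

For an interval $J=[u,v]$, let $V_J$ be the part of $V$ carried by $J$, with
$U(x_u)$ and $U(x_v)$ counted with weight $1/2$. Let $\mu_J$ be the law of the
interior spins given $x_u$ and $x_v$. The symbols $\E_J$, $\Var_J$ and
$\nabla_J$ refer to this law and these spins. The \emph{truncated model} has
all spins restricted to $[-R,R]$, for a fixed $R\ge2$. In that model,
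constants may depend on $R$.

\section{Kinks and Energy Barriers}
\label{sec_kink}

\subsection{Complex Kinks}

\begin{proof}[{\sc Proof of Theorem~\ref{thm_kink}}]
Let $\cK(\gamma)$ be the set of complex solutions $z=x+\mathrm iy$
of~\eqref{stat} with two properties. First, $y\ge0$ everywhere or $y\le0$
everywhere. Second, after a translation, $x_n\le0$ for $n\le0$ and $x_n\ge0$
for $n\ge1$. We have
\begin{equation}
\label{reim}
\tfrac\gamma2\Delta x=(x^2-3y^2-1)x\;,\qquad
\tfrac\gamma2\Delta y=(3x^2-y^2-1)y\;.
\end{equation}
Read as linear recursions, these equations show that $x$ has at most one zero,
located at its sign change, and that $y$ has no zero unless $y\equiv0$. The
maximum principle gives $|z_n|^2\le1+2\gamma$, and $|z_n|\le1$ if $z$ is real.
A real element of $\cK(\gamma)$ is thus convex where it is negative and
concave where it is positive. So the real elements are exactly the kinks.

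\smallskip\noindent\emph{Step 1: compactness.}
Let $\gamma$ vary in a compact subset of $(0,\infty)$. Translate $z$ as above,
and suppose $y\ge0$. On $n\ge2$, we have $x>0$ and
$-\frac\gamma2\Delta x\ge x-x^3$. Take an interval in this half-line which is
long enough for $-\frac\gamma2\Delta$ to have lowest Dirichlet eigenvalue at
most $1/2$. Multiply the eigenfunction by a constant so that it touches $x$
from below. At the point of contact, $x^2\ge1/2$. Hence $x_n\ge1/\sqrt2$ for
all $n\ge C$.

The bounded sequence $j_n=\operatorname{Im}(\overline{z_n}z_{n+1})$ satisfies
\begin{equation}
\label{current}
j_n-j_{n-1}=\tfrac4\gamma|z_n|^2x_ny_n\;,
\end{equation}
so that $\sum_{n\ge C}y_n\le C'$. Consider a pointwise limit of sequences
$z^k_{\cdot+n_k}$, with $z^k$ as above and $n_k\to\infty$. It solves the
recursion, its real part is at least $1/\sqrt2$, and its imaginary part is
nonnegative and summable. For this limit, $j_n\to0$ at both ends, so
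by~\eqref{current} it is real. By the maximum principle it equals $1$.

Thus $z_n\to1$ uniformly over our family, and by symmetry $z_{-n}\to-1$
uniformly. Since $\pm1$ are hyperbolic fixed points of the recursion, the
convergence is uniformly exponential. The family is therefore compact in the
affine space $\sgn+\ell^1$, modulo translations.

\smallskip\noindent\emph{Step 2: openness.}
Let $x$ be a kink with $x_0\le0<x_1$. For a finitely supported $w=xu$,
summation by parts gives
\begin{equation}
\label{gs}
\langle w,\cH_xw\rangle=\frac\gamma2\sum_nx_nx_{n+1}(u_{n+1}-u_n)^2
+2\sum_nx_n^2w_n^2\;.
\end{equation}
Taking $u_0=u_1$, we see that $\cH_x\ge c$ on the hyperplane
$\{x_1w_0=x_0w_1\}$. Hence, apart from at most one simple eigenvalue, the
spectrum of $\cH_x$ lies in $[c,\infty)$.

Now let $z\in\cK(\gamma)$, and let $z'=x'+\mathrm iy'$ be a nearby solution,
for a nearby real coupling $\gamma'$. We claim that $z'\in\cK(\gamma')$. The
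sign condition on $x'$ holds because $x$ has at most one zero. If $y>0$, then
$y'>0$ on a long interval, and $y'\ge0$ on the tails by the maximum principle.
The case $y<0$ is the same. If $y\equiv0$ and $y'\not\equiv0$, then
by~\eqref{reim} $y'$ is a zero mode of a real Schr\"odinger operator close to
$\cH_x$. It must be the ground state of that operator, so it has constant
sign.

\smallskip\noindent\emph{Step 3: finiteness.}
The map $z\mapsto\frac\gamma2\Delta z+z-z^3$ from $\sgn+\ell^1$ to $\ell^1$ is
holomorphic, and Fredholm of index zero. By Lyapunov--Schmidt reduction, its
zero set is locally a finite-dimensional analytic set. By Steps 1 and 2,
$\cK(\gamma)/\Z$ is a compact complex space.

For large $|\zeta|$, the sum $\sum_n(1-z_n^2)/(\zeta-z_n)$ is a holomorphic
function on this space, so it is constant on each component. As a function of
$\zeta$, the sum determines the values $z_n\ne\pm1$, which are its poles. On a
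component of $\cK(\gamma)$, each $z_n$ therefore takes countably many values,
and hence is constant. So $\cK(\gamma)/\Z$ is finite.

\smallskip\noindent\emph{Step 4: counting.}
The multiplicity of an isolated zero of a holomorphic map is positive and is
conserved under perturbation. It equals one exactly when the zero is
nondegenerate. By Steps 1 and 2, the total multiplicity of $\cK(\gamma)/\Z$ is
independent of $\gamma$.

For small $\gamma$, each $z_n$ lies within $O(\gamma)$ of a symbol $-1$, $0$ or
$1$. By contraction in $\ell^\infty$, the symbols determine $z$. Thus $z$ is
real and nondegenerate, and its index is the number of zero symbols. Being a
kink, $z$ has nondecreasing symbols. If there were two or more zero symbols,
then $z_n$ would be $\gamma/2+O(\gamma^2)$ at the first and
$-\gamma/2+O(\gamma^2)$ at the last, contrary to monotonicity. So the total
multiplicity is at most two.

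On the other hand, there are two kinks for every $\gamma$. They are obtained
by minimising $V$ under each of the two symmetries, where one may assume
$0\le x_n\le1$ for $n\ge1$. Hence these are the only kinks, and they are
nondegenerate. They depend continuously on $\gamma$, so their indices keep the
values $0$ and $1$.
\end{proof}

\subsection{Energy Barriers}

Let $\xi$ be the positive normalised eigenvector of $\cH_S$ for the eigenvalue
$-\nu$. It is even. We shall often use the inequality
\begin{equation}
\label{sub}
V(x\vee y)+V(x\wedge y)\le V(x)+V(y)\;,
\end{equation}
which holds bond by bond.

\begin{lemma}
\label{lem_energy}
\begin{itemize}
\item[(a)] If $x\in\R^\Z$ has a crossing at $(0,1)$, then $V(x)\ge E_B$.
Minimising sequences approach $\{B,-B\}$ uniformly. If $x_0=0$, then
$V(x)\ge E_S$. Minimising sequences approach $\{S,-S\}$ uniformly on each
half-line.
\item[(b)] There is a nondecreasing, piecewise linear path $\phi(t)$,
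$|t|\le t_1$, from $B$ to $B_{\cdot+1}$, such that
$\langle\xi,\phi(t)\rangle=t$ and $V(\phi(t))\le E_S-ct^2$. For small $|t|$,
it is given by $\phi(t)=S+t\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Replace $x_n$ by $-|x_n|$ for $n\le0$ and by $|x_n|$ for $n\ge1$. This
lowers $V$ by $\gamma|x_nx_{n+1}|$ for each other crossing. Among such folded
sequences, a minimiser exists by pointwise compactness. Its finitely supported
perturbations still have a crossing, so it is a kink with nonnegative Hessian.
Hence it equals $B$. By Fatou's lemma, folded minimising sequences lose no
energy at infinity, and so converge uniformly. Any additional crossing would
then cost a positive amount. The second claim follows in the same way, because
the odd extension of a positive half-line minimiser is a kink.

(b) We first note that $B\le S\le B_{\cdot+1}$. By symmetry it suffices to
check this on $n\ge0$. Let $x,x'$ be solutions which are positive on $n\ge1$,
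with limit $1$ and $x_0\le0\le x_0'$. If $t=\inf_{n\ge1}x'_n/x_n$ were less
than $1$, it would be attained. This is impossible because $tx$ is a strict
subsolution.

Next, $\xi\le C(B_{\cdot+1}-S)$ by the maximum principle on the tails. Since
\[
\nabla V(S+t\xi)=t\xi\,(-\nu+3tS\xi+t^2\xi^2)\;,
\]
the sequence $S+t_0\xi$ is a subsolution below $B_{\cdot+1}$ for small $t_0>0$.
The gradient flow starting there is increasing, and its energy stays below
$E_S-c$. Its limit is a kink different from $S$, lying between $S$ and
$B_{\cdot+1}$, so it equals $B_{\cdot+1}$. Approximate this trajectory by a
polygon, parametrise it by $\langle\xi,\cdot\rangle$, and set
$\phi(-t)_n=-\phi(t)_{-n}$.
\end{proof}

Concatenating translates of $\phi$ gives a continuous family
$(\Phi^y)_{y\in\R}$. It is monotone in $y$, and satisfies
$\Phi^j=B_{\cdot-j}$ for $j\in\Z$ and $V(\Phi^y)\le E_S$ for all $y$.

\begin{remark}
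\label{rem_cut}
If $V_J\le C$, then among any $k$ sites of $J$ there is one with
$\bigl||x_i|-1\bigr|\le Ck^{-1/2}$. We may cut the configuration there and
continue it by $\pm1$, at a cost $O(1/k)$. Thus Lemma~\ref{lem_energy}(a)
applies, up to $o(1)$, to any part of $J$ flanked by stretches of diverging
length. The costs of several such parts add up.
\end{remark}

We fix a small constant $\eta_0\in(0,B_1/2)$. It is chosen so that the
positivity properties of Hessians used below survive perturbations of the
configuration of size $2\eta_0$ in $\ell^\infty$. A configuration is
\emph{regular} on an interval if, on that interval, it is within $\eta_0/3$ of
a constant $\pm1$ or of a translate of $\pm B$. By
Lemma~\ref{lem_energy}(a) there is a $c_0>0$ such that $x$ is regular on $\Z$
whenever $V(x)\le c_0$, or $x$ has a crossing and $V(x)\le E_B+c_0$.

\section{Local Estimates}
\label{sec_loc}

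In this section we work in the truncated model.

\subsection{Windows}

The configuration space of a window $J$ can be divided into $\e^{o(1/\eps)}$
cubes with side of order $\eps$. On each of them $V_J$ varies by $o(1)$. Hence
\begin{equation}
\label{laplace}
\mu_J(A)\lesssim\exp\bigl\{-\bigl(\inf_AV_J-\min V_J\bigr)/\eps\bigr\}\;,
\end{equation}
and the reverse inequality holds if $A$ is a cube with side of order $\eps$.
The same is true if some spins are frozen, or confined to intervals of fixed
length.

\begin{lemma}
\label{lem_path}
Suppose that every $x\in A$ is joined to a point $x'$ by a path on which
$V_J\le V_J(x)+h+o(1)$.
\begin{itemize}
\item If $A$ is the whole space and $x'$ is independent of $x$, then
$\Var_Jf\lesssim\e^{h/\eps}\E_J|\nabla_Jf|^2$.
\item If always $V_J(x')\le V_J(x)-k$, then
$\E_J[f^2\one_A]\lesssim\e^{h/\eps}\E_J|\nabla_Jf|^2+\e^{-k/\eps}\E_Jf^2$.
\end{itemize}
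\end{lemma}

\begin{proof}
This is the argument of~\cite{HKS}. Let $Q$ be a cube containing a point
$x\in A$. The path yields a self-avoiding chain of adjacent cubes from $Q$ to
the cube $Q'$ containing $x'$. Apply the Poincar\'e inequality for Lebesgue
measure to each pair of consecutive cubes. With $f_{Q'}$ the Lebesgue average
over $Q'$, this gives
\[
\E_J[(f-f_{Q'})^2\one_Q]\lesssim\e^{h/\eps}\E_J|\nabla_Jf|^2\;.
\]
In the second case we also have
$\mu_J(Q)f_{Q'}^2\lesssim\e^{-k/\eps}\E_Jf^2$. Now sum over $Q$.
\end{proof}

Let $\Gamma_J=\{V_J\ge r^{1/3}\}$. If both endpoints of $J$ are good, we define
a reference profile with the same boundary signs: either a constant $\pm1$, or
$\pm B$ centred at the middle of $J$. Let $\mathcal R_J$ be the event that all
interior spins are within $\eps$ of this profile.

\begin{lemma}
\label{lem_win}
Let $J=[u,v]$ be a window.
\begin{itemize}
\item[(a)] For all boundary values,
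$\E_J[f^2\one_{\Gamma_J}]\lesssim\e^{E_S/\eps}\E_J|\nabla_Jf|^2+\negl\E_Jf^2$.
\item[(b)] If $u$ and $v$ are good, then
$\Var_Jf\lesssim D^{-1}\E_J|\nabla_Jf|^2$.
\item[(c)] If $u$ and $v$ are good, and $A$ is the event that $x$ is not
regular on $J$, then
\[
\E_J[f^2\one_A]\lesssim D^{-1}\E_J|\nabla_Jf|^2
+\e^{-c_0/\eps}\E_J[f^2\one_{\mathcal R_J}]\;.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Steepest descent leads from $x$ to a critical point of $V_J$. There the
maximum principle gives $|x_n|\le1+C\e^{-c\min(n-u,v-n)}$. Let
$k=\lceil\log r\rceil$, $p=u+k$ and $p'=v-k$. At a cost $o(1)$, we may assume
that $|x|\le1$ on $[p,p']$. By symmetry, suppose $x_p\ge0$.

Set $\Psi^y=S_{\cdot-p}\wedge(-\Phi^y)$. Between $p$ and $p'$, replace $x$ by
$x\vee\Psi^y$, with $y$ running from $-\infty$ to $p'-k$. By~\eqref{sub}, the
energy increases by at most
\[
V_{[p,p']}(\Psi^y)-V_{[p,p']}(x\wedge\Psi^y)+o(1)\;.
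\]
If $\Psi^y_p<0$, then $\Psi^y=-\Phi^y$ on $[p,p']$, and the first term is at
most $E_S$. If $\Psi^y_p=0$, the first term is at most $\frac32E_S$
by~\eqref{sub}. In that case $x\wedge\Psi^y$ goes from $0$ to $-1+o(1)$, so its
energy is at least $\frac12E_S-o(1)$. In both cases the increase is at most
$E_S+o(1)$. The final configuration has $V_J\le Ck\ll r^{1/3}$, and
Lemma~\ref{lem_path} applies.

(b) Replacing the boundary values by $\pm1$ changes $V_J$ by $o(1)$. Clipping
the spins continuously to $[-1,1]$ then lowers the energy. Extend $x$ to $\Z$
by its boundary values. By symmetry, assume $x_v=1$. The sequence
$x\wedge\Phi^y$ has a crossing, so~\eqref{sub} gives
\[
V(x\vee\Phi^y)\le V(x)+V(\Phi^y)-E_B\le V(x)+E_S-E_B\;.
\]
If $x_u=1$, letting $y$ run from $+\infty$ to $-\infty$ leads to the constant
$1$.

If $x_u=-1$, stop at an integer $j$ in the middle of $J$. The resulting
configuration $\tilde x=x\vee\Phi^j$ has $V(\tilde x)\le V(x)$. Then follow
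$\tilde x\wedge\Phi^y$, with $y$ running from $-\infty$ to $j$. The same energy
bound holds, because $\tilde x\vee\Phi^y$ has a crossing, and the path ends at
$\Phi^j$. The boundary values move only by $o(1)$, so they can be kept fixed at
a cost $o(1)$. Apply Lemma~\ref{lem_path}.

(c) By~\eqref{laplace}, $\mu_J(A)\lesssim\e^{-c_0/\eps}$ and
$\mu_J(\mathcal R_J)\gtrsim1$. The claim follows from (b), by comparing $f$ with
$\E_Jf$ on both events.
\end{proof}

\subsection{Wells and Saddles}

Consider an interval $[u,v]$ of any length, with good endpoints, and write
$\mu=\mu_{[u,v]}$. A sign pattern $s$ matching the boundary signs is
\emph{admissible} if its sign changes are at least $r$ apart, and none lies in
$[u,u+r]$ or $[v-r,v]$.

Let $x^s$ be the profile equal to a translate of $\pm B$ within distance $r/4$
of each sign change, and to $s_i$ elsewhere. We truncate $S$, $\phi(t)$ and
$\xi$ at the same distance whenever they are inserted in the chain. The
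resulting errors are $O(\e^{-cr})$, which is smaller than any power of $\eps$,
and we do not display them. Define the boxes and box averages
\[
Q_s=\{x:|x_i-x^s_i|\le\eta_0\text{ for }u<i<v\}\;,\qquad
\bar f(s)=\E[f\,|\,Q_s]\;.
\]
By Theorem~\ref{thm_kink} and a partition of unity on scale $r$, the Hessian
of $V$ is at least $c$ on $Q_s$. The Brascamp--Lieb inequality~\cite{BL} gives
\begin{equation}
\label{BL}
\E[(f-\bar f(s))^2\one_{Q_s}]\le C\eps\,\E[|\nabla f|^2\one_{Q_s}]\;.
\end{equation}

Let $\cI=[1-\eta_0,1+\eta_0]$. The \emph{core} at $p$ is
$K=\{i:|i-p|\le r/4+2\}$. A \emph{core measure} is a measure on configurations
in $K$ whose two end spins lie in $\pm\cI$. We need two examples.
\begin{itemize}
\item $A_B$ is Lebesgue measure on the box of radius $\eta_0$ around $B$.
\item $A_S$ is surface measure on the section
$\{S+z:z\perp\xi,\ \|z\|_\infty\le\eps^{0.45}\}$.
\end{itemize}

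\begin{lemma}
\label{lem_ins}
There are a number $\zeta>0$, a positive function $\psi$ on $\cI$, and numbers
$\fz(A)$, all depending on $\eps$, with the following property. Take an
interval of length $n\ge r/8$, with boundary values $y,y'\in\pm\cI$. Place in
it at most two core measures $A$, possibly translated or with reversed sign,
at distance at least $r/8$ from each other and from the ends. Confine all
other spins to $\pm\cI$, with matching signs. Then the integral of
$\e^{-V/\eps}$ equals
\[
(1+o(1))\,\zeta^n\psi(|y|)\psi(|y'|)\prod\fz(A)\;.
\]
Moreover, $\fz(A_B)=(1+o(1))\rho$ and
$\fz(A_S)=(1+o(1))D\rho\sqrt{2\pi/\nu\eps}$.
\end{lemma}

\begin{proof}
Let $Z_n(y,y')$ be the integral without cores, with all spins in $\cI$. On
$\cI$ we have $U''\ge1$. Couple synchronously two reflected Langevin dynamics
with ordered boundary values. Their difference $d\ge0$ satisfies
$\dot d\le\frac\gamma2\Delta d-d$. Hence
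\[
|\partial_y\partial_{y'}\log Z_n|=\frac\gamma{2\eps}|\partial_{y'}\E x_1|
\le\frac C\eps\e^{-cn}=o(1)\;.
\]
It follows that $Z_n(y,y')Z_n(w,w')=(1+o(1))Z_n(y,w')Z_n(w,y')$. Let $\zeta$ and
$\psi$ be the top eigenvalue and normalised eigenfunction of the kernel $Z_1$
on $L^2(\cI)$. Integrating against $\psi(w)\psi(w')$ gives
$Z_n(y,y')=(1+o(1))\zeta^n\psi(y)\psi(y')$. Applying this to each stretch
outside the cores proves the product formula.

To evaluate $\fz(A)$, take $n=r$ and boundary values $\mp1$, and divide by
$Z_r(1,1)$. In each integral the exponent is uniformly convex. Points at
Euclidean distance more than $\eps^{0.45}$ from the centre have relative weight
at most $\eps^{-Cr}\exp(-c\eps^{-0.1})=o(1)$. On the remaining set, the cubic
terms are $o(\eps)$. The integrals are thus asymptotically Gaussian. The ratios
of Dirichlet determinants converge to $d_B$ and $d_S$, and restriction to
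$\xi^\perp$ divides the latter by $-\nu$. We obtain $\fz(A_B)\sim\rho$ and
$\fz(A_S)\sim(\nu/2\pi\eps|d_S|)^{1/2}\e^{-E_S/\eps}$, as claimed.
\end{proof}

\begin{lemma}[Hop of a kink]
\label{lem_hop}
Let $s,s'$ be admissible patterns differing at a single site $p$, with core
$K$. Then
\[
\mu(Q_s)\bigl(\bar f(s)-\bar f(s')\bigr)^2
\le\frac{1+o(1)}D\,\eps\,\E\bigl[\omega_{ss'}|\nabla_Kf|^2\bigr]
+\e^{o(1/\eps)}\E\bigl[|\nabla f|^2\one_{Q_s\cup Q_{s'}}\bigr]\;.
\]
Here $0\le\omega_{ss'}\le1$ vanishes a.e.\ unless $\sgn x\in\{s,s'\}$. The sets
$\{\omega_{ss'}>\eps\}$ belonging to different pairs $\{s,s'\}$ are disjoint.
\end{lemma}

\begin{proof}
Let $x(t)$ be $x^s$ with the moving kink replaced by $\pm\phi(t)$, centred at
$p$. Let $z$ range over the vectors orthogonal to $\xi_{\cdot-p}$ with
$|z_i|\le\eps^{0.45}$ on $K$ and $|z_i|\le\eta_0$ elsewhere. The map
$(t,z)\mapsto x(t)+z$ is injective, with Jacobian $1$.

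Fix a small $t_2>0$. On the image of this map, set $\omega=1$ if $|t|\le t_2$
and $\omega=\eps$ otherwise. Elsewhere set $\omega=0$. Where $\omega=1$, the
site $p$ is the only one with $|x_p|<\eta_0$. This gives the stated properties
of $\omega$.

Put $\mathcal V(t,z)=V(x(t)+z)-V(x(0)+z)$. Since
$\nabla V(\phi(t))=-\nu t\xi+O(t^2)$ in $\ell^1$, Taylor's formula yields
\begin{equation}
\label{taylor}
\mathcal V(t,z)=V(\phi(t))-E_S+O(t^2\eps^{0.45}+|t|\eps^{0.9})\;.
\end{equation}
Therefore
$\int|\dot x(t)|^2\omega^{-1}\e^{\mathcal V/\eps}\dd t=(1+o(1))\sqrt{2\pi\eps/\nu}$,
uniformly in $z$.

Choose $z$ with density $\e^{-V(x(0)+z)/\eps}/Z_S$, and choose $t'$ uniformly
in $[t_1-\eps,t_1]$. Let $f_\pm$ be the mean of $f(x(\pm t')+z)$. By the
Cauchy--Schwarz inequality,
\[
(f_+-f_-)^2\le(1+o(1))\sqrt{2\pi\eps/\nu}\;Z_S^{-1}
\int\omega\,|\nabla_Kf|^2\e^{-V/\eps}\dd x\;.
\]
By Lemma~\ref{lem_ins},
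$Z_S=(1+o(1))D\sqrt{2\pi/\nu\eps}\int_{Q_s}\e^{-V/\eps}\dd x$. This gives the
first term of the claim, with $f_\pm$ in place of the box averages.

Finally, by~\eqref{taylor} and the value of $Z_S$, the laws of $x(\pm t')+z$
have densities $\lesssim1$ with respect to $\mu(\cdot\,|Q_s)$ and
$\mu(\cdot\,|Q_{s'})$. By~\eqref{BL}, replacing $f_\pm$ by the box averages
costs only the second term.
\end{proof}

\section{Transfer Operator and Upper Bound}
\label{sec_up}

\subsection{Correlation Length}

This subsection applies to both the original and the truncated model. Let $T$
be the integral operator with kernel $\e^{-V_{[0,1]}(x,y)/\eps}$. It is positive
semidefinite. Denote its eigenvalues by $\zeta_0>\zeta_1\ge\cdots$, and its
normalised eigenfunctions by $\psi_0>0,\psi_1,\dots$ The limit $\mu_\infty$ is
the Markov chain with kernel $T(x,y)\psi_0(y)/\zeta_0\psi_0(x)$ and invariant
law $\pi=\psi_0^2\dd x$.

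Rescale the two half-lines by $x=\pm1+\sqrt\eps y$. By dominated convergence,
$T/\sqrt\eps$ tends in Hilbert--Schmidt norm to the direct sum of two copies of
a Gaussian kernel. Thus $\zeta_0\sim c\sqrt\eps$, and
\[
\zeta_1=\e^{-m}\zeta_0\ \text{ with } m\to0\;,\qquad
\zeta_2\le q\zeta_0\ \text{ with a fixed } q<1\;.
\]
Moreover $\psi_0$ is even, $\psi_1$ is odd, and $\theta=\psi_1/\psi_0$ satisfies
$\|\theta-\sgn\|_{L^2(\pi)}\to0$.

We have $T^n(x,y)\lesssim\zeta_0^n$ and $\operatorname{Tr}T^N\ge\zeta_0^N$. If an
event $A$ depends on the spins in two disjoint windows $J,J'$, it follows that
\begin{equation}
\label{LD}
\mu_N(A)\lesssim\exp\bigl\{-\inf_A(V_J+V_{J'})/\eps\bigr\}\;.
\end{equation}
The same holds for a single window. With $s_i=\sgn x_i$, the spectral
decomposition of $T$ gives
\begin{equation}
\label{twopoint}
\E[s_0s_k]=\pi(\theta\sgn)^2\,\frac{\e^{-mk}+\e^{-m(N-k)}}{1+\e^{-mN}}
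+O(q^{k\wedge(N-k)})\;.
\end{equation}

\begin{lemma}
\label{lem_m}
We have $m=(2+o(1))\rho$. Let $\mathcal B$ be the event that $x$ is within
$\eta_0$ of $\pm B$ on $[-r/2,r/2]$. Then
$\mu_N(\mathcal B)=(1+o(1))\rho\tanh(\rho N)$ for
$\e^{\delta/\eps}\le N\le\infty$.
\end{lemma}

\begin{proof}
By~\eqref{LD}, $\mu_\infty(s_0\ne s_a)\lesssim\rho$, so~\eqref{twopoint} gives
$m\lesssim\rho$. Let $Y=\frac14(s_{a+1}-s_{-a})(s_1-s_0)$. By~\eqref{twopoint},
\[
\E Y=(1+o(1))\frac m2\tanh\frac{mN}2+\negl\;.
\]
If $Y\ne\one_{\mathcal B}$, then $(0,1)$ is a crossing, and one of two cases
occurs.
\begin{itemize}
\item There is another crossing at a distance between $r/2-1$ and $a+1$.
By~\eqref{LD} and Remark~\ref{rem_cut}, this has probability $\lesssim\rho^2$.
\item The event $\mathcal B$ fails and $s_{-a}\ne s_{a+1}$. Then
$V_{[-r,r]}\ge E_B+c$, and on a ring there is a further crossing outside
$[-a,a+1]$. This has probability $\lesssim\e^{-c/\eps}\rho\min(1,\rho N)$.
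\end{itemize}
Hence $\mu_N(\mathcal B)=\E Y+o(\rho\tanh\rho N)$. For $N=\infty$, compare
$\mathcal B$ with the event that $x$ is within $\eta_0$ of a constant $\pm1$ on
the same interval. The latter has probability $1-o(1)$. Since $\psi_0$ is even,
Lemma~\ref{lem_ins} gives $\mu_\infty(\mathcal B)=(1+o(1))\rho$. Both claims
follow.
\end{proof}

Let $f,g$ be odd functions of $x_{-2r},\dots,x_{2r}$, each either bounded by
$1$ or equal to $x_0$. Suppose that $f-s_0$ and $g-s_0$ tend to $0$ in
$\mu_\infty$-probability. Write $f_i,g_i$ for their translates.
Then~\eqref{twopoint} holds for $\E[f_0g_k]$ when $k\wedge(N-k)\ge5r$, with a
factor $1+o(1)$ on the main term and with remainder
$O(q^{k\wedge(N-k)-5r})$. Summing over $k$, we obtain for
$\e^{\delta/\eps}\le N<\infty$
\begin{equation}
\label{cov}
\Cov\Bigl(\sum_if_i,\sum_ig_i\Bigr)=(1+o(1))\frac N\rho\tanh(\rho N)\;.
\end{equation}

\subsection{A Test Function}

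We now work in the original model. Let $\Theta$ be the odd function with limits
$\pm1$ whose derivative is proportional to
$\e^{-\nu t^2/2\eps}\one_{|t|\le\eps^{0.4}}$. Let $\chi\in[0,1]$ be a Lipschitz
function of the $\ell^\infty$-distance from $x$ to $\{S,-S\}$ on $[-r/2,r/2]$.
We take $\chi=1$ up to distance $\eta_0/2$, and $\chi=0$ beyond $\eta_0$. Set
\[
L=\chi\,\langle\xi,x\rangle+(1-\chi)x_0\;,\qquad
h=\frac{\Theta_-+\Theta_+}2+\frac{1-\Theta_-\Theta_+}2\,\Theta(L)\;,
\]
where $\Theta_\pm=\Theta(x_{\pm2r})$. The function $h$ is a smoothed majority of
the signs of $x_{-2r}$, $L$ and $x_{2r}$. Our test function is $F=\sum_ih_i$,
the sum of its translates.

\begin{prop}
\label{prop_up}
For $\e^{\delta/\eps}\le N<\infty$, we have
$\cE(F)\le(1+o(1))\lambda_\star\Var F$ and $\Var(F-M)=o(\Var F)$. Moreover,
$\lambda_\infty\le(1+o(1))\lambda_\star$.
\end{prop}

\begin{proof}
Let $\mathcal G$ be the event that $x$ is within $\eta_0/2$ of $\pm S$ on
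$[-6r,6r]$. We first claim that $|L|\le\eps^{0.4}$ implies
$V_{[-r/2,r/2]}\ge E_S-o(1)$. We also claim that it implies $\mathcal G$, if in
addition $x_{-2r}x_{2r}<0$ and $V_{[-7r,7r]}\le E_S+c$ for a small $c>0$.

If $\chi=0$, both claims follow from Lemma~\ref{lem_energy}(a). If $\chi>0$,
let $w=\chi\xi+(1-\chi)e_0$, where $e_0$ is the coordinate vector. The operator
$\cH_S$ is positive definite on $w^\perp$ exactly when
$\langle w,\cH_S^{-1}w\rangle<0$. The vectors with this property and with
$\langle w,\xi\rangle>0$ form a convex cone. This cone contains $\xi$, and it
contains $e_0$ by~\eqref{gs}. So $\cH_S\ge c$ on $w^\perp$. Cutting $x$ as in
Remark~\ref{rem_cut} produces a sequence $\pm(S+z)$ with
$\|z\|_\infty\le2\eta_0$ and $\langle w,z\rangle=o(1)$. Its energy is at least
$E_S+c\|z\|_2^2-o(1)$. The claims follow.

Suppose now that $\nabla h\ne0$. Then one of $x_{-2r},L,x_{2r}$ has modulus at
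most $\eps^{0.4}$. Moreover, either a second one is equally small, or the other
two have opposite signs. This forces $V_{[-10r,10r]}\ge H-o(1)$, except when
the small one is $L$, $x_{-2r}x_{2r}<0$, and no crossing lies at a distance
between $2r$ and $9r$ from the origin. In that case the ring has a crossing
further away. By~\eqref{LD} and the claims,
\[
\mu_N(\nabla h\ne0,\ \mathcal G^c)\lesssim
\e^{-H/\eps}+\e^{-(E_S+c)/\eps}\min(1,\rho N)
\lesssim\e^{-c'/\eps}D\rho\tanh(\rho N)\;.
\]

We have $\cE(F)=N\eps\,\E[\nabla h\cdot\nabla F]$, and
$|\nabla h\cdot\nabla F|\le Cr/\eps$. On $\mathcal G$, the functions $h_j$ with
$0<|j|\le4r$ are locally constant, and $h=\Theta(\langle\xi,x\rangle)$.

Consider the core measure $\eps\,\Theta'(\langle\xi,x\rangle)^2\dd x$ on the box
of radius $\eta_0$ around $S$. The function $V+\nu\langle\xi,x\rangle^2$ is
uniformly convex there. The computation in Lemma~\ref{lem_ins} therefore gives
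\[
\fz=(1+o(1))\,\fz(A_S)\,\eps\int\Theta'(t)^2\e^{\nu t^2/2\eps}\dd t
=(4+o(1))D\rho\;.
\]
Comparing with the event $\mathcal B$ of Lemma~\ref{lem_m}, we get
$\cE(F)\le(4+o(1))ND\rho\tanh(\rho N)$. The first two assertions now follow
from~\eqref{cov}. For $N=\infty$, use $\sum_{i=1}^nh_i$ and let $n\to\infty$.
\end{proof}

\section{A Weighted Poincar\'e Inequality}
\label{sec_meso}

We return to the truncated model, and introduce the block length
\[
\ell=\lfloor\e^{\kappa/\eps}\rfloor\;,\qquad
0<\kappa<\min\{\delta/2,\ c_0/3,\ E_B/2,\ E_S-E_B\}\;.
\]

\subsection{One and Two Particles}

For $n<2\ell$, give the edge $(k,k+1)$ of $\{0,\dots,n\}$ the weight
$W_k=\frac12(k+1)(n-k)$. On the triangle $\{0\le i\le j\le n\}$, give each edge
the weight belonging to the coordinate which changes along it.

\begin{lemma}
\label{lem_disc}
If $G$ has mean zero on $\{0,\dots,n\}$, then
$\sum G^2\le\sum_eW_e(\nabla_eG)^2$. For any $G$ on the triangle,
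\[
\sum G^2\le\sum_e(W_e+4\ell^{3/2})(\nabla_eG)^2+5\ell^{3/2}\sum_iG(i,i)^2\;.
\]
\end{lemma}

\begin{proof}
For the first claim, write $(n+1)\sum G^2=\sum_{i<j}(G_j-G_i)^2$. Then use the
Cauchy--Schwarz inequality and the identity $\sum_{i\le k<j}(j-i)=(n+1)W_k$.

For the second claim, let $\mathcal A$ be the weighted Laplacian of the
triangle. For every positive $\varphi$, we have
$\sum_eW_e(\nabla_eG)^2\ge-\sum G^2\mathcal A\varphi/\varphi$. Take
$\varphi=j-i+\sqrt\ell$. Since $W_k-W_{k-1}=n/2-k$, we have
$\mathcal A\varphi=-(j-i)$ off the diagonal. On the diagonal,
$\mathcal A\varphi\le\ell^2$. Thus
\[
\sum G^2\,\frac{j-i}{\varphi}\le\sum_eW_e(\nabla_eG)^2+\ell^{3/2}\sum_iG(i,i)^2\;.
\]
It remains to add $\sum G^2\sqrt\ell/\varphi$. We bound this sum using
\[
G(i,j)^2\le2G(i,i)^2+2(j-i)\sum_k\bigl(G(i,k+1)-G(i,k)\bigr)^2\;.\qedhere
\]
\end{proof}

\subsection{Blocks with Good Boundary Values}

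\begin{prop}
\label{prop_good}
Let $\ell\le v-u<2\ell$, let $u$ and $v$ be good, and let $\mu=\mu_{[u,v]}$. Let
$\Omega_1$ be the event that any $r$ consecutive sites include a good one. Let
$\Omega_2$ be the event that $[u,u+r]$ and $[v-r,v]$ contain no crossing. For
every $f$ there is a constant $b$ such that
\[
\E[(f-b)^2\one_{\Omega_1\cap\Omega_2}]\le
\frac{1+o(1)}D\sum_i\frac{(i-u)(v-i)}2\,\eps\,\E[(\partial_if)^2\one_{\Omega_2}]
+\frac{\ell^{7/4}}D\,\cE(f)\;.
\]
\end{prop}

\begin{proof}
If the boundary signs agree, let $b=\bar f(s)$ for the constant pattern $s$.
Otherwise, let $b$ be the uniform average of $\bar f(s)$ over the admissible
patterns with one sign change. Put $g=f-b$ and $\Omega=\Omega_1\cap\Omega_2$.
Let $\mathcal D_j$ be the event that $x$ is not regular on
$[j-2r,j+2r]\cap[u,v]$, and let $\mathcal D=\bigcup_j\mathcal D_j$. Set
\[
X=\E[g^2\one_\Omega]\;,\qquad Y=\E[g^2\one_{\Omega\cap\mathcal D}]\;.
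\]

\noindent\emph{Step 1: defects.}
Fix $j$. Let $u'$ be the first good site in $[j-4r,j-3r]$, or $u'=u$ if
$j-4r\le u$. Define $v'$ symmetrically, and let $J=[u',v']$. These sites exist
on $\Omega$. For each interval $J_0$, the event $\{J=J_0\}$ does not depend on
the spins in the interior of $J_0$.

Take a configuration in $\Omega$, and replace its spins in the interior of $J$
by an element of $\mathcal R_J$. The result is again in $\Omega$. Indeed, the
endpoints of $J$ are good, and the new spins are good except at $O(\log r)$
sites. They change sign only in the middle of $J$, which has length at least
$3r$.

We may thus apply Lemma~\ref{lem_win}(c) for all outer spins compatible with
$\Omega$, and its last term is supported in $\Omega$. Summing over $J_0$ and
$j$ gives
\begin{equation}
\label{Y}
Y\lesssim D^{-1}\cE(f)+\ell\,\e^{-c_0/\eps}X\;.
\end{equation}

\noindent\emph{Step 2: boxes.}
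If $x\in\Omega\setminus\mathcal D$, then $s=\sgn x$ is admissible and
$x\in Q_s$. To see this, compare $x_i$ with the profile which approximates $x$
around $i$. At the site $i$, this profile equals $x^s_i+o(1)$, unless it is a
kink centred beyond $u$ or $v$. In that case it is within $\eta+\eta_0/3$ of
$s_i$, because it is monotone and the endpoint is good. By~\eqref{BL},
\begin{equation}
\label{X}
X\le Y+C\cE(f)+\sum_s\mu(Q_s)\bar g(s)^2\;.
\end{equation}

Call $s$ \emph{tight} if two of its sign changes are exactly $r$ apart. In that
case $Q_s\subset\mathcal D$. A stretch of $r$ sites without a good site has
energy at least $c\sqrt r$. So~\eqref{laplace} gives $\mu(\Omega\,|Q_s)\ge1/2$
for every admissible $s$. Together with~\eqref{BL}, this yields
\begin{equation}
\label{tight}
\sum_{s\text{ tight}}\mu(Q_s)\bar g(s)^2\le4Y+C\cE(f)\;.
\end{equation}

\noindent\emph{Step 3: motion of kinks.}
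The constant pattern contributes nothing to the sum in~\eqref{X}. The patterns
with one sign change form an interval, on which $\bar g$ has mean zero. Group
the other patterns according to the positions of all but their first two sign
changes. Each group is a triangle as in Lemma~\ref{lem_disc}, and its diagonal
consists of tight patterns. By Lemma~\ref{lem_ins}, $\mu(Q_s)$ is constant up
to a factor $1+o(1)$ on the interval and on each triangle.

Apply Lemma~\ref{lem_disc} to each group, and Lemma~\ref{lem_hop} to each edge.
For $i$ in the core of the hop $e$, we have
$W_e\le\frac12(i-u)(v-i)+Cr\ell$. Each pattern belongs to at most four edges,
so $\sum_e\omega_e\le(1+4\eps)\one_{\Omega_2}$. By~\eqref{X} and~\eqref{tight},
$X$ is therefore bounded by the main term of the proposition plus
\[
\e^{o(1/\eps)}\bigl[(\ell^{3/2}D^{-1}+\ell^2)\cE(f)+\ell^{3/2}Y\bigr]\;.
\]
Now insert~\eqref{Y}. By the choice of $\kappa$, the resulting multiple of $X$
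is $o(X)$, and the other terms are $o(\ell^{7/4}D^{-1})\cE(f)$.
\end{proof}

\subsection{Blocks with Arbitrary Boundary Values}

Let $A=[u_A,v_A]$ have length $\ell$. Its \emph{margins} are the windows
$[u_A-r^2-1,u_A-1]$ and $[v_A+1,v_A+r^2+1]$. Let $A^+$ be the union of $A$ and
its margins. Let $\Gamma^{\rm out}$ be the union of the events $\Gamma_J$ over
the two margins, and $\Gamma^{\rm in}$ their union over the windows $J\subset A$
of length $r$. Put
\[
\Gamma^A=\Gamma^{\rm out}\cup\Gamma^{\rm in}\;,\qquad
w^A_i=\tfrac12(i-u_A)_+(v_A-i)_+\;,\qquad g_A=f-\E_Af\;.
\]

\begin{prop}
\label{prop_block}
Under $\mu_{A^+}$, with arbitrary boundary values,
\begin{align}
\label{sharp}
\E[g_A^2\one_{(\Gamma^A)^c}]&\le\frac1D\sum_{i\in A^+}\bigl(w^A_i+o(\ell^2)\bigr)\cE_i(f)\;,\\
\label{rough}
\E[g_A^2]&\lesssim\e^{E_S/\eps}\sum_{i\in A^+}\cE_i(f)\;.
\end{align}
\end{prop}

\begin{proof}
Outside $\Gamma^A$, any $r$ consecutive sites of $A^+$ include a good one.
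Outside $\Gamma^{\rm out}$, the same is true within each margin, and each margin
contains at most $Cr^{1/3}$ crossings. We can then define $u$ as the first good
site of the left margin which is followed, within that margin, by $r$ bonds
without a crossing. Define $v$ symmetrically.

The event $\{(u,v)=(u_0,v_0)\}$ is the intersection of two events. One is the
event $\Omega_2$ for $[u_0,v_0]$. The other does not depend on the interior
spins of $[u_0,v_0]$. Apply Proposition~\ref{prop_good} conditionally, and sum
over the at most $r^4$ pairs $(u_0,v_0)$. Because of the factor
$\one_{\Omega_2}$, the main terms are carried by disjoint events. We obtain a
function $b$, independent of the interior spins of $A$, such that
$\E[(f-b)^2\one_{(\Gamma^A)^c}]$ is bounded by the right-hand side
of~\eqref{sharp}.

By~\eqref{laplace}, $\mu_A(\Gamma^{\rm in})=\negl$. Since $\E_Ag_A=0$, it
follows that
\[
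\E[g_A^2\one_{(\Gamma^A)^c}]\le\E[(f-b)^2\one_{(\Gamma^A)^c}]+\negl\E g_A^2\;.
\]
In the interior of $A$ we have $\partial_ig_A=\partial_if$, and in the margins
$\partial_ig_A=\partial_if-\E_A\partial_if$. So Lemma~\ref{lem_win}(a) gives
\[
\E[g_A^2\one_{\Gamma^A}]\lesssim\e^{E_S/\eps}\sum_{i\in A^+}\cE_i(f)+\negl\E g_A^2\;.
\]
Adding the two bounds proves~\eqref{rough}, since
$\ell^2D^{-1}\lesssim\e^{E_S/\eps}$. Inserting~\eqref{rough} in the first bound
proves~\eqref{sharp}.
\end{proof}

\section{Hidden Ising Chain and Lower Bound}
\label{sec_low}

Let $N\ge\e^{\delta/\eps}$ be finite, and set $N_1=\lceil\rho^{-2}\rceil$. If
$N>3N_1$, let $\Lambda_0$ be an arc of length $N_1$, and let $\Lambda_j$ be this
arc enlarged by $j\ell$ sites on each side. If $N\le3N_1$, let all $\Lambda_j$
be the whole ring.

\subsection{Bounded Spins}

\begin{prop}
\label{prop_ising}
In the truncated model, under $\mu=\mu_{\Lambda_5}$ with arbitrary boundary
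values,
\[
\E\Var_{\Lambda_0}f\le(1+o(1))\lambda_\star^{-1}\cE(f)\;.
\]
\end{prop}

\begin{proof}
\emph{Step 1: hidden spins.}
For bounded spins, $T$ and $\psi_0$ lie between $\e^{-C/\eps}$ and
$\e^{C/\eps}$. The transition density of $\mu_\infty$ with respect to $\pi$
therefore satisfies, uniformly in $x$ and $y$,
\begin{equation}
\label{kernel}
\e^{-C/\eps}\le\frac{T^n(x,y)}{\zeta_0^n\psi_0(x)\psi_0(y)}
=1+\e^{-mn}\theta(x)\theta(y)+O(\e^{C/\eps}q^n)\;.
\end{equation}
For $n\ge a$, dropping the remainder causes a relative error $\negl$. Taking
$n=2a$ and $y=-x$ shows that $\e^{-ma}|\theta|<1$.

In $\Lambda_3$, choose alternating \emph{nodes} $n_j$ and \emph{marks} $p_j$,
with $n_{j-1}<p_j<n_j$ and all spacings in $[a,2a]$. For an arc, the first and
last nodes are its endpoints. Define a measure $\tilde\mu$ as follows.
\begin{itemize}
\item The spins outside the interior of $\Lambda_3$ are drawn from $\mu$.
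\item The other node values $y_j=x_{n_j}$, and signs $\tau_{p_j}=\pm1$, are
drawn with weight
\[
\prod_j\bigl(1+\tau_{p_j}\e^{-m(p_j-n_{j-1})}\theta(y_{j-1})\bigr)
\bigl(1+\tau_{p_j}\e^{-m(n_j-p_j)}\theta(y_j)\bigr)\prod_j\pi(\mathrm dy_j)\;.
\]
\item The bridges between consecutive nodes are drawn independently from their
Gibbs laws.
\end{itemize}
Sum over the signs and use~\eqref{kernel}. This shows that the law of $x$ under
$\tilde\mu$ has density $1+\negl$ with respect to $\mu$.

Integrating instead over the $y_j$ gives the factors
$1+\tau_{p_j}\tau_{p_{j+1}}\e^{-m(p_{j+1}-p_j)}$. These are the weights of an
Ising chain with nearest-neighbour correlation $\e^{-m}$, observed at the
marks. We fill in this chain $\tau$ between the marks, conditionally
independently of $x$.

Let $\cF$ be generated by the spins $x_i$ outside the interior of $\Lambda_3$
and the signs $\tau_i$ outside the interior of $\Lambda_1$. For the ring, $\cF$
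is trivial. Given the spins outside the interior of $\Lambda_0$, the spins
inside are independent of $\cF$. With $\hat f=\tilde\E[f\,|\,\tau,\cF]$, we
deduce that
\begin{equation}
\label{split}
\E\Var_{\Lambda_0}f\le(1+o(1))
\Bigl[\tilde\E\Var(f\,|\,\tau,\cF)+\tilde\E\Var(\hat f\,|\,\cF)\Bigr]\;.
\end{equation}

\noindent\emph{Step 2: fast variables.}
Given $\tau$ and $\cF$, the node values are independent. Given the node values
as well, the bridges are independent. Let $A_j$ be a block of length $\ell$
containing $[n_{j-1},n_{j+1}]$. The function $\E_{A_j}f$ depends neither on
$y_j$ nor on the two adjacent bridges. Applying the Efron--Stein inequality
twice, and then~\eqref{rough}, we get
\[
\tilde\E\Var(f\,|\,\tau,\cF)\le C\sum_j\E g_{A_j}^2
\lesssim\ell\,\e^{E_S/\eps}\cE(f)\;.
\]
Since $\kappa<E_B$, this is $o(\lambda_\star^{-1})\cE(f)$.

\smallskip\noindent\emph{Step 3: block dynamics of the Ising chain.}
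Let $\ell'=\ell-14a$. For each interval $I$ of length $\ell'$, resample at rate
one the signs in the interior of $I$ which are not fixed by $\cF$. For an Ising
bridge of length $k$,
\[
\tilde\E[\tau_j\,|\,\tau_0,\tau_k]
=\frac{\tau_0\sinh m(k-j)+\tau_k\sinh mj}{\sinh mk}\;.
\]
Consider two configurations differing at one site, and couple the updates
monotonically. The discrepancy is removed by $\ell'-1$ of the updates. It is a
boundary value for at most two others. Each of these creates on average at most
$\sum_{j=1}^{\ell'-1}\sinh(mj)/\sinh(m\ell')$ new discrepancies; shorter bridges
create fewer. By path coupling~\cite{BuDy}, the gap of this dynamics is at least
\[
\sum_{j=1}^{\ell'-1}\Bigl[1-\frac{\cosh m(j-\ell'/2)}{\cosh(m\ell'/2)}\Bigr]
=(1+o(1))\frac{m^2\ell^3}{12}\;.
\]
Let $f_I$ be $\hat f$ minus its average under the update of $I$, and let
$\|\cdot\|$ be the norm of $L^2(\tilde\mu)$. Then
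\begin{equation}
\label{isinggap}
\tilde\E\Var(\hat f\,|\,\cF)\le\frac{12+o(1)}{m^2\ell^3}\sum_I\|f_I\|^2\;.
\end{equation}

\noindent\emph{Step 4: back to the diffusion.}
Only intervals $I$ meeting $\Lambda_1$ contribute to~\eqref{isinggap}. Let $A$
be such an interval enlarged by $7a$ sites on each side, so that
$A^+\subset\Lambda_3$. The function $\tilde\E[\E_Af\,|\,\tau,\cF]$ does not
depend on the signs in the interior of $I$. It is therefore orthogonal to
$f_I$, and $\|f_I\|^2=\tilde\E[f_Ig_A]$.

Each window contains at most one node, so~\eqref{laplace} gives
$\tilde\mu(\Gamma^A\,|\,\tau,\cF)=\negl$. Hence
$\|f_I\one_{\Gamma^A}\|=\negl\|f_I\|$, and
\[
\|f_I\|\le\|g_A\one_{(\Gamma^A)^c}\|+\negl\|g_A\|\;.
\]
By Proposition~\ref{prop_block}, $\|f_I\|^2$ is bounded by the right-hand side
of~\eqref{sharp}. For each $i$ we have $\sum_Aw^A_i\le\ell^3/12$. The
right-hand side of~\eqref{isinggap} is thus at most $(1+o(1))\cE(f)/Dm^2$. By
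Lemma~\ref{lem_m}, $Dm^2=(1+o(1))\lambda_\star$.
\end{proof}

\subsection{Removal of the Cut-Offs}

We return to the original model, and use the correlation inequality of Ding,
Song and Sun~\cite{DSS}, in the form stated in~\cite[Section~2]{BaDa}. It says
that for a ferromagnetic $\varphi^4$ measure on a finite set, with an arbitrary
external field, $\Cov(x_i,x_j)$ is nonnegative and at most its value in zero
field. Combining it with Griffiths' inequality and~\eqref{cov}, we have, for
all boundary values,
\begin{equation}
\label{DSS}
\Var_{\Lambda_0}x_i\le C\;,\qquad \sum_j\Cov_{\Lambda_0}(x_i,x_j)\le C/\rho\;.
\end{equation}
If $i$ is an endpoint of $\Lambda_0$ and $i'$ is its interior neighbour, then
\begin{equation}
\label{deriv}
\partial_i\E_{\Lambda_0}f=\E_{\Lambda_0}\partial_if
+\frac\gamma{2\eps}\Cov_{\Lambda_0}(f,x_{i'})\;.
\end{equation}

\begin{proof}[{\sc Proof of Theorem~\ref{thm_main}}]
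The upper bound is Proposition~\ref{prop_up}. By local convergence,
$\lambda_\infty\ge\limsup_N\lambda_N$. It remains to prove the lower bound for
finite $N$.

\smallskip\noindent\emph{Step 1: reduction to arcs.}
Suppose $N>3N_1$. Let $P$ be the average of $\E_{\Lambda_0}$ over the $N$
translates of $\Lambda_0$, and set $[f]=\max_i\|\partial_if\|_\infty$. The
functions $[f]M\pm f$ are increasing. So the FKG inequality and~\eqref{DSS}
bound the covariance in~\eqref{deriv} by $C[f]/\rho$. Consequently
\[
[Pf]\le\Bigl(1-\frac{N_1-1-C/(\eps\rho)}N\Bigr)[f]\;.
\]
The operator $P$ is self-adjoint, Lipschitz functions are dense, and
$\Var f\le C_N[f]^2$. The same factor therefore bounds $P$ on functions of mean
zero. This means that
\begin{equation}
\label{arcs}
\Var f\le\frac{1+o(1)}{N_1}\sum_{\Lambda_0}\E\Var_{\Lambda_0}f\;.
\end{equation}

\noindent\emph{Step 2: large spins.}
In this step and the next, $C$ is independent of $R$, and $R$ is large. Fix a
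site $j$, let $d_i$ be the distance from $i$ to $j$, and set
\[
Q=\sum_i4^{-d_i}x_i^2\;,\qquad
\mathcal L=\sum_i2^{-d_i}(\eps\partial_i^2-\partial_iV\,\partial_i)\;.
\]
A direct computation gives
\[
\eps\,\e^{-Q/\eps}\mathcal L\e^{Q/\eps}\le C-\sum_i8^{-d_i}x_i^4\le C-Q^2/3\;.
\]
Let $\Upsilon=\e^{Q/\eps}+\e^{R^2/\eps}$. Then $-\eps\mathcal L\Upsilon/\Upsilon$
is at least $R^4/8$ on $\{|x_j|>R\}$, and at least $-C\e^{(C-R^2)/\eps}$
everywhere. Integration by parts gives
$-\E[g^2\mathcal L\Upsilon/\Upsilon]\le\sum_i2^{-d_i}\cE_i(g)$, as
in~\cite{BBCG}. Hence
\begin{equation}
\label{lyap}
\E[g^2\one_{|x_j|>R}]\le\frac{C\eps}{R^4}\sum_i2^{-d_i}\cE_i(g)
+C\e^{(C-R^2)/\eps}\E g^2\;.
\end{equation}

Take $g=f-\E_{\Lambda_0}f$. Then $\cE_i(g)\le\cE_i(f)$, except at the two
endpoints of $\Lambda_0$. There, \eqref{DSS} and~\eqref{deriv} give
$\cE_i(g)\le2\cE_i(f)+C\eps^{-1}\E g^2$. Let $\Xi$ be the event that
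$|x_j|\le R$ for all $j\in\Lambda_5$. Summing~\eqref{lyap} over $j\in\Lambda_5$,
we obtain
\[
\E[g^2\one_{\Xi^c}]\le C\sum_i2^{-\operatorname{dist}(i,\Lambda_5)}\cE_i(f)
+(CR^{-4}+o(1))\E g^2\;.
\]

\noindent\emph{Step 3: conclusion.}
Given its neighbours, a spin satisfies $|x_i|\ge\max(R,|x_{i\pm1}|)$ with
probability at most $\e^{-cR^3/\eps}$. Suppose the boundary values of
$\Lambda_0$ lie in $[-R,R]$. By considering the largest interior spin, we see
that all interior spins lie in $[-R,R]$ with conditional probability $1-o(1)$.
Writing $\E^R$ for expectations in the truncated model, we deduce that
\[
\E[g^2\one_\Xi]\le\E[(f-\E^R_{\Lambda_0}f)^2\one_\Xi]+o(1)\E g^2\;.
\]
Conditionally on $\Xi$ and on the spins outside the interior of $\Lambda_5$,
Proposition~\ref{prop_ising} applies. Altogether,
\[
(1-CR^{-4}-o(1))\,\E\Var_{\Lambda_0}f\le
\frac{1+o(1)}{\lambda_\star}\sum_{i\in\Lambda_5}\cE_i(f)
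+C\sum_i2^{-\operatorname{dist}(i,\Lambda_5)}\cE_i(f)\;.
\]
If $N\le3N_1$, this is a Poincar\'e inequality for $\mu_N$. Otherwise, insert it
in~\eqref{arcs} and use $\ell=o(N_1)$. In both cases,
$\lambda_N\ge(1-CR^{-4}-o(1))\lambda_\star$. Let $\eps\to0$, and then
$R\to\infty$.
\end{proof}

\begin{proof}[{\sc Proof of Corollary~\ref{cor}}]
The spectral measure of $F/\|F\|_2$ is supported in $[\lambda_N,\infty)$, and
its mean is at most $(1+o(1))\lambda_N$. So the semigroup $P_t$ of~\eqref{sde}
satisfies
\[
\sup_{t\ge0}\|P_tF-\e^{-\lambda_\star t}F\|_2=o(\|F\|_2)\;.
\]
Since $\|M-F\|_2=o(\|F\|_2)$, the first claim follows.

If $\rho N\to0$, then $|F/N|\le1$ and $\E(F/N)^2\to1$ by~\eqref{cov}. Thus
$(F/N)^2\to1$ in $L^2$. Together with the estimate on $P_tF$, this determines
recursively the limit of the expectation of any product of values of $F/N$ at
times $t_k/\lambda_\star$. These limits are the moments of the two-state chain.
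\end{proof}

\appendix
\section{Rings of Subexponential Length}
\label{app}

We prove Theorem~\ref{thm_arr}. By Theorem~\ref{thm_main} and passage to
subsequences, we may assume that $N\to\infty$ and $\eps\log N\to0$. Powers of
$N$ are then absorbed by $\lesssim$.

\subsubsection*{Upper bound on the gap}

Define $F$ as in Section~\ref{sec_up}, but with $L=x_0$, and with $r$ replaced
by $r'=\min(r,\lfloor N/30\rfloor)$. If $\nabla h\ne0$, the ring has a spin of
modulus at most $\eps^{0.4}$. At distance at least $2r'$ from it, there is
either a second such spin or a crossing. By~\eqref{LD} and
Remark~\ref{rem_cut}, $\cE(F)\lesssim\e^{-H/\eps}$. (For $N\le r^3$, apply the
Laplace bound to the whole ring.) On the other hand, $F$ is odd and equals
$\pm N$ with probability $1-o(1)$. Thus $\lambda_N\lesssim\e^{-H/\eps}$.

\subsubsection*{Lower bound on the gap}

By Steps 2 and 3 in the proof of Theorem~\ref{thm_main}, it suffices to show
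that $\Var f\lesssim\e^{H/\eps}\cE(f)$ in the truncated model.

Suppose first that $N\le r^3$, so that Lemma~\ref{lem_path} applies to the whole
ring. By~\eqref{sub}, the droplets $\Phi^y\wedge(-B)$ have energy at most $H$.
Grow such a droplet until it covers half of the ring. Then shrink the
complementary droplet in the same way, with signs reversed. This gives a path
$\Psi_t$ from $-1$ to $1$ with $V(\Psi_t)\le H+o(1)$. Given $x$, clip it to
$[-1,1]$ and then follow $x\vee\Psi_t$. By~\eqref{sub}, the energy rises by at
most $H+o(1)$, and the claim follows.

Suppose now that $N>r^3$. Define the boxes $Q_s$ for the patterns on the ring
whose sign changes are at least $r$ apart. Write $\pm$ for the two constant
patterns, and put $g=f-\bar f(+)$. Define $X$ and $Y$ as in
Proposition~\ref{prop_good}, with $\Omega=\Omega_1$. Lemma~\ref{lem_win}(a)
gives $\E g^2\lesssim\e^{E_S/\eps}\cE(f)+X$. The proofs of~\eqref{Y}, \eqref{X}
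and~\eqref{tight} are unchanged, with $N$ in place of $\ell$.

Any nonconstant pattern becomes tight after at most $N$ hops of a single kink.
Along the way, the weight of its box changes by a factor $1+o(1)$. Each edge and
each tight pattern is used by at most $N^2$ starting patterns. By
Lemma~\ref{lem_hop},
\[
\sum_{s\ne\pm}\mu(Q_s)\bar g(s)^2\lesssim D^{-1}\cE(f)+Y\;.
\]
Combining these estimates, we obtain
\begin{equation}
\label{last}
\Var f\lesssim\e^{E_S/\eps}\cE(f)+\bigl(\bar f(+)-\bar f(-)\bigr)^2\;.
\end{equation}

Let $s_\pm$ be a pattern with sign $\pm$ except on a droplet of length $r$.
By~\eqref{LD}, $\mu(Q_\pm)\to1/2$. By Lemma~\ref{lem_ins}, every box with two
kinks has weight $(\frac12+o(1))\rho^2$. Since $s_+$ and $s_-$ are joined by at
most $2N$ hops,
\[
\bigl(\bar f(s_+)-\bar f(s_-)\bigr)^2\lesssim(D\rho^2)^{-1}\cE(f)\;.
\]

It remains to compare $\bar f(s_+)$ with $\bar f(+)$; the other sign is
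symmetric. Let $J$ be the window of length $3r$ centred on the droplet. Draw the
spins outside the interior of $J$ from $\mu(\cdot\,|Q_+)$, conditioned on the
endpoints of $J$ being good. This condition has probability $1-o(1)$. For
$s\in\{+,s_+\}$, draw the interior spins from $\mu_J(\cdot\,|Q_s)$. By
Lemma~\ref{lem_ins}, the resulting law has bounded density with respect to
$\mu(\cdot\,|Q_s)$. So by~\eqref{BL}, the squared difference between $\bar f(s)$
and the mean of $f$ under this law is at most $C\rho^{-2}\cE(f)$. Finally,
\eqref{laplace} and Lemma~\ref{lem_win}(b) give
\[
\bigl(\E_J[f\,|\,Q_s]-\E_Jf\bigr)^2\le\frac{\Var_Jf}{\mu_J(Q_s)}
\lesssim(D\rho^2)^{-1}\E_J|\nabla_Jf|^2\;.
\]
The law of the outer spins is the same for both patterns, and has bounded
density with respect to $\mu$. Integrating, we get
$(\bar f(s_+)-\bar f(+))^2\lesssim\e^{H/\eps}\cE(f)$. Together
with~\eqref{last}, this completes the proof. \qed

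\end{document}
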